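\documentclass[11pt]{amsart}
\usepackage{amsfonts,amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\W}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\ov}{\overline}
\newcommand{\ft}{\widehat}

\begin{document}

\title[Star-shaped domains and the Spectral Set Conjecture]
{Star-shaped domains, perturbed cubes and the Spectral Set Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
The Spectral Set Conjecture is known to be true for convex domains. We show that it does not survive an arbitrarily small smooth departure from convexity. For every $d\ge 6$ there are diffeomorphisms of $\R^d$, arbitrarily close to the identity in $C^\infty$, which carry the unit cube to a spectral set that does not tile, and others which carry it to a tile that is not spectral.

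We then show that both directions of the conjecture fail for star-shaped domains in every dimension $d\ge 4$, and for topological balls in every dimension $d\ge3$. The same method gives a star-shaped translational tile with no periodic tiling.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $\W\subset\R^d$ be a bounded open set, and write $\ee(t)=e^{2\pi i t}$. A set $\Lambda\subset\R^d$ is a {\em spectrum} of $\W$ if the functions $\ee(\lambda\cdot x)$, $\lambda\in\Lambda$, are an orthogonal basis of $L^2(\W)$. A set $T\subset\R^d$ is a {\em tiling complement} of $\W$ if almost every point lies in exactly one of the sets $\W+t$, $t\in T$. We say that $\W$ is {\em spectral} if it has a spectrum, and a {\em tile} if it has a tiling complement. The same words are used for finite subsets of a discrete Abelian group.

Fuglede \cite{fug} proved that a lattice is a tiling complement exactly when its dual lattice is a spectrum. His {\em Spectral Set Conjecture} asserts that the spectral sets are precisely the tiles. Tao \cite{tao} found a spectral set in $\R^5$ which does not tile. Both directions were then disproved for $d\ge 3$ in \cite{mat,hadamard,kolmat,fmm}, and recently for $d=2$ by Zhang \cite{zhang}. For convex domains, on the other hand, Lev and Matolcsi \cite{levmat} proved the conjecture in all dimensions.

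This leaves the problem of whether some condition on the shape of $\W$, weaker than convexity, is enough. Greenfeld and Kolountzakis \cite{gk} showed that connectedness is not. They obtained connected spectral non-tiles for $d\ge5$ (their method gives $d\ge4$ when applied to \cite{zhang}), and connected non-spectral tiles for sufficiently large $d$. They asked about lower dimensions, and whether any topological condition forces either direction of the conjecture. Closeness to a cube was studied by Kolountzakis and {\L}aba \cite{nearcube}. They proved the conjecture for sets close to an interval, and the direction ``tile $\Rightarrow$ spectral'' for sets close to a square. They also showed that for $d\ge3$ a near-cubic tile need not tile with a lattice, which does not decide whether it is spectral.

We show that neither the topology of a ball, nor star-shapedness, nor $C^\infty$-closeness to the cube saves either direction. In Section \ref{sec:keys} we determine all tilings and all spectra of a domain whose flat faces have been given small bumps and dents. In Section \ref{sec:cube} we apply this to the cube in dimension $d\ge6$ (Theorem \ref{th:cube}). No earlier counterexample is needed there. In Section \ref{sec:low} we use the finite examples of \cite{zhang} to obtain star-shaped counterexamples for $d\ge4$ (Theorem \ref{th:star}) and topological balls for $d\ge3$ (Theorem \ref{th:ball}). Section \ref{sec:periodic} deals with periodic tilings.

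In Section \ref{sec:low} we use Hadamard matrices, as do Kolountzakis and Matolcsi \cite{hadamard}, following \cite{tao,mat}. A finite set $A$ has spectrum $\Theta$ exactly when the matrix $(\ee(\theta\cdot a))_{\theta\in\Theta,\,a\in A}$ is a complex Hadamard matrix, that is, square with orthogonal rows. One Hadamard matrix is realized in this way by many different sets. In \cite{hadamard} this freedom serves to lower the dimension, and here it serves to control the shape. We also borrow the use of layers with no common spectrum or tiling complement from \cite{kolmat,fmm}, and the description of tilings by functional equations from Greenfeld and Tao \cite{gt}. Forcing a tiling by jigsaw-like bumps is a standard device (see e.g.\ \cite{gt}). The point of Section \ref{sec:keys} is that such bumps impose an exact condition on every spectrum as well.

\section{Domains with bumps and dents}\label{sec:keys}

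We write $\chi_E$ for the indicator function of $E$, $\delta_S$ for the sum of unit masses at the points of $S$, and $\ft f(\xi)=\int f(x)\ee(-\xi\cdot x)\,dx$. The standard basis vectors are $e_i$, the open ball of radius $\eta$ about $0$ is $B_\eta$, and $\T=\R/\Z$.

Let $P\subset\R^d$, $d\ge2$, be bounded and open. A {\em key} in direction $i$ is a pair $D,U$ of finite non-empty subsets of $\partial P$ with $|D|=|U|$, such that $P$ coincides with $\{x_i>a_i\}$ near each $a\in D$ and with $\{x_i<u_i\}$ near each $u\in U$. Fix finitely many keys $(D_r,U_r)$, in directions $i_r$, with all the sets $D_r,U_r$ pairwise disjoint. We call their elements {\em marked points}. For each direction $i$ that occurs we assume:
\begin{itemize}
\item[$(*)$] there is $\rho>0$ such that every point of $\ov P$ is an endpoint of a segment of length $\rho$ which lies in $\ov P$ and is orthogonal to $e_i$.
\end{itemize}

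Choose $\delta<\rho/2$ so small that the balls of radius $5\delta$ about the marked points are disjoint, and $P$ coincides with the relevant half-space in each of them. When the direction $i$ is understood, $x'$ denotes $x$ with its $i$-th coordinate removed. Choose smooth functions $\psi:\R\to[0,1]$ and $\beta_r:\R^{d-1}\to[0,1]$, supported in $B_\delta$, which equal $1$ at the origin and nowhere else. We take the $\beta_r$ to be distinct and to have the same integral, so that $\beta_s\le\beta_r$ implies $s=r$. Put
$$
X(x)=\sum_r\ \sum_{c\in D_r\cup U_r}\beta_r(x'-c')\,\psi(x_{i_r}-c_{i_r})\,e_{i_r}.
$$
Let $0<\eps<\delta/2$ satisfy $\eps\sup\|DX\|<1$. Then $\Phi=\mathrm{id}+\eps X$ is a diffeomorphism of $\R^d$, and we call $\W=\Phi(P)$ the {\em keyed domain}.

Within distance $5\delta$ of a marked point $c$, with $i=i_r$, the set $\W$ is given by $x_i-c_i>\eps\beta_r(x'-c')$ if $c\in D_r$ (a dent), and by $x_i-c_i<\eps\beta_r(x'-c')$ if $c\in U_r$ (a bump). Elsewhere it coincides with $P$. Thus, with $C_r=\{x:0<x_{i_r}<\eps\beta_r(x')\}$,
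\begin{equation}\label{eq:chi}
\chi_\W=\chi_P+\sum_r\chi_{C_r}*(\delta_{U_r}-\delta_{D_r})\quad\text{a.e.}
\end{equation}
In particular $|\W|=|P|$. Let $D_r^*=D_r+\eps e_{i_r}$ and $U_r^*=U_r+\eps e_{i_r}$ be the tips of the dents and of the bumps. We first check that only a matching bump can reach the tip of a dent.

\begin{lemma}\label{lem:tip}
Let $a^*\in D_r^*$, $y\in\ov\W$ and $t=a^*-y$. If $\W\cap(\W+t)=\emptyset$, then $y\in U_r^*$.
\end{lemma}
\begin{proof}
Write $i=i_r$, $a^*=a+\eps e_i$ and $y=\Phi(y_0)$ with $y_0\in\ov P$. By $(*)$ there is $q\in\ov P$ such that $q-y_0$ has length $2\delta$ and is orthogonal to $e_i$. The point
$$
x=\Phi(q)+t=a+\eps e_i+(q-y_0)+\eps\bigl(X(q)-X(y_0)\bigr)
$$
lies in $\ov\W+t$, hence not in the open set $\W$. Since $|X|\le1$, we have $|x-a|<5\delta$ and $|x'-a'|>\delta$. Therefore $x_i\le a_i$, that is,
$$
1+X_i(q)-X_i(y_0)\le0 .
$$
As $0\le X_i\le1$, this forces $X_i(y_0)=1$. So $y_0\in D_s\cup U_s$ for some $s$ with $i_s=i$, and $t=a-y_0$.

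If $y_0\in D_s$, then $a+\delta e_i$ lies in both $\W$ and $\W+t$, which is excluded. Hence $y_0\in U_s$. The disjointness of $\W$ and $\W+t$ near $a$ now says that $\beta_s\le\beta_r$, so $s=r$.
\end{proof}

\begin{theorem}\label{th:keys}
Let $\W$ be the keyed domain.

{\rm (a)} A set $T$ is a tiling complement of $\W$ if and only if it is a tiling complement of $P$ and
\begin{equation}\label{eq:tmatch}
T+D_r=T+U_r\quad\text{for all } r.
\end{equation}

{\rm (b)} A set $\Lambda$ is a spectrum of $\W$ if and only if it is a spectrum of $P$ and
\begin{equation}\label{eq:smatch}
\sum_{a\in D_r}\ee(\xi\cdot a)=\sum_{u\in U_r}\ee(\xi\cdot u)\quad\text{for all } r \text{ and all }\xi\in\Lambda-\Lambda .
\end{equation}
\end{theorem}
\begin{proof}
We use two facts from \cite{packing}. First, if $\Lambda$ gives an orthogonal system on $E$ then $|\ft{\chi_E}|^2*\delta_\Lambda\le|E|^2$, with equality a.e.\ exactly when $\Lambda$ is a spectrum. Second, let $f,g\ge0$ have the same finite positive integral, and suppose that $f*\delta_S=c$ and $g*\delta_S\le c$ a.e. Then $g*\delta_S=c$ a.e., because $f*(c-g*\delta_S)=0$. We call this the packing principle.

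(a) Each of the sets $D_r$, $U_r$ has a translate inside $P\cap\W$. So if $T$ is a tiling complement of $P$ or of $\W$, the sums $T+D_r$ and $T+U_r$ have no repetitions. The ``if'' part now follows from \eqref{eq:chi}.

Conversely, let $T$ be a tiling complement of $\W$. The sets $\ov\W+t$ form a locally finite cover of $\R^d$. For $t\in T$ and $a^*\in D_r^*$, the point $t+a^*$ is a limit of points outside $\ov\W+t$, so it lies in $\ov\W+t_1$ for some other $t_1\in T$. By Lemma \ref{lem:tip} it lies in $t_1+U_r^*$. Thus $T+D_r\subseteq T+U_r$ for all $r$, and \eqref{eq:chi} gives $\chi_P*\delta_T\le1$. By the packing principle $\chi_P*\delta_T=1$ a.e. Using \eqref{eq:chi} again, we see that none of the inclusions is strict.

(b) If \eqref{eq:smatch} holds, then $\ft{\chi_\W}=\ft{\chi_P}$ on $\Lambda-\Lambda$ by \eqref{eq:chi}. So $\Lambda$ is orthogonal on $\W$ if and only if it is orthogonal on $P$. By the two facts above it is then a spectrum of both sets or of neither. It remains to prove that every spectrum $\Lambda$ of $\W$ satisfies \eqref{eq:smatch}.

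For every $t$, the map $f\mapsto|\W|^{-1/2}\ft f|_\Lambda$ is unitary from $L^2(\W+t)$ onto $\ell^2(\Lambda)$. It is therefore bounded on $L^2(S)$ for every bounded open set $S$. Let $\cH(S)\subseteq\ell^2(\Lambda)$ be the closure of the image of $L^2(S)$. We claim that
\begin{equation}\label{eq:local}
S_1-S_2\subseteq(\W-\W)\setminus\{0\}\quad\Longrightarrow\quad\cH(S_1)\perp\cH(S_2).
\end{equation}
(This kind of locality also underlies the weak tiling theorem of \cite{levmat}.) Indeed, any $x_1\in S_1$ and $x_2\in S_2$ have disjoint neighbourhoods inside one translate of $\W$. By compactness, compactly supported $f_1\in L^2(S_1)$ and $f_2\in L^2(S_2)$ can be cut into finitely many pieces, so that any piece of $f_1$ and any piece of $f_2$ have disjoint supports inside one translate of $\W$. The images of two such pieces are orthogonal, and \eqref{eq:local} follows.

Fix $r$, a point $a^*\in D_r^*$, and numbers $0<\eta,\tau<\delta/2$. By Lemma \ref{lem:tip}, the compact set $a^*-\bigl(\ov\W\setminus(U_r^*+B_\eta)\bigr)$ lies in the open set $\W-\W$. This remains true when $a^*$ is replaced by any point close enough to it. Hence there is a non-empty open set $S\subseteq(a^*+B_\eta)\setminus\ov\W$ such that \eqref{eq:local} applies to $S$ and $\W\setminus(U_r^*+\ov{B_\eta})$. Taking the orthogonal complement in $\ell^2(\Lambda)=\cH(\W)$, we get
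$$
\cH(S)\subseteq\cH(U_r^*+B_\eta).
$$

Translation by $x$ acts on $\ell^2(\Lambda)$ as multiplication by $\ee(-\lambda\cdot x)$, so the inclusion persists when both sets are translated by $x$. The sets $S+x$ with $|x|<\tau+\eta$ cover $a^*+B_\tau$. Since $a^*\in D_r^*$ was arbitrary,
$$
\cH(D_r^*+B_\tau)\subseteq\cH(U_r^*+B_{\tau+2\eta}).
$$
The set $U_r^*+B_{2\delta}$ lies in a translate of $\W$, where our map is an isometry. We may therefore let $\eta\to0$, and obtain $\cH(D_r^*+B_\tau)\subseteq\cH(U_r^*+B_\tau)$.

If $E$ lies in a translate of $\W$, the orthogonal projection onto $\cH(E)$ has matrix $|\W|^{-1}\ft{\chi_E}(\lambda-\mu)$, $\lambda,\mu\in\Lambda$. This applies to $E=U_r^*+B_\tau$ and to $E=D_r^*+B_\tau$. The difference of the two projections is positive semidefinite, and its diagonal is zero because $|U_r|=|D_r|$. Hence it is zero, and so
$$
\ft{\chi_{B_\tau}}(\xi)\Bigl(\sum_{u\in U_r}\ee(-\xi\cdot u)-\sum_{a\in D_r}\ee(-\xi\cdot a)\Bigr)=0\qquad(\xi\in\Lambda-\Lambda).
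$$
For given $\xi$ the first factor is non-zero when $\tau$ is small. This proves \eqref{eq:smatch}.
\end{proof}

We shall also need a remark on star-shapedness. Let $g_0,g_1$ be smooth compactly supported functions on $\R^{d-1}$, and let $c$ be a point with $c_i=1/2$. Then for small $\eps$ the perturbed slab
\begin{equation}\label{eq:slab}
\{x:\ \eps g_0(x')<x_i<1+\eps g_1(x')\}
\end{equation}
is star-shaped about $c$. Indeed, $F_j=x_i-\eps g_j(x')$ satisfies $(x-c)\cdot\nabla F_j=F_j-\frac12+O(\eps)$ uniformly in $x$. So a ray from $c$ can cross the boundary surfaces $F_0=0$ and $F_1=1$ only outwards.

\section{The Spectral Set Conjecture fails near the cube}\label{sec:cube}

We now put keys on the cube $Q=(0,1)^d$. Write $d=b+h$, and denote points by $(y,z)\in\R^b\times\R^h$. Let $W\subseteq\{0,1\}^b\setminus\{0\}$ be a set which generates $\Z^b$. For each $w\in W$ let a finite subgroup $H_w\le\T^h$ and a point $s_w\in\T^h$ be given, and let $H_w^\perp\le\Z^h$ be the annihilator of $H_w$. These data define two systems of equations, one for a function $f:\Z^b\to\T^h$ and one for a function $\alpha:\Z^h\to\T^b$:
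\begin{align}
f(p+w)-f(p)&\in s_w+H_w &&(w\in W,\ p\in\Z^b),\tag{T}\label{eq:T}\\
w\cdot\bigl(\alpha(k+j)-\alpha(k)\bigr)&=j\cdot s_w &&(w\in W,\ k\in\Z^h,\ j\in H_w^\perp).\tag{S}\label{eq:S}
\end{align}

\begin{proposition}\label{prop:cube}
There are keys on $Q$ such that the keyed domain is a tile if and only if \eqref{eq:T} has a solution, and is spectral if and only if \eqref{eq:S} has a solution.
\end{proposition}
\begin{proof}
Define a $b\times b$ matrix $M$ by $(Mp)_l=p_l-\frac1b\sum_{m>l}p_m$. It is triangular with ones on the diagonal. So $M\Z^b$ is a tiling complement of $(0,1)^b$, and the dual lattice $\{\eta:M^{\top}\eta\in\Z^b\}$ is a spectrum.

Let $w\in W$, and let $i$ be the last index with $w_i=1$. Then $(Mw)_i=1$ and $|(Mw)_l|<1$ for $l\ne i$. Hence there is a point $y_w$ in the relative interior of the facet $y_i=0$ of $[0,1]^b$ such that $y_w+Mw$ is in the relative interior of the opposite facet. Identify $\T^h$ with $[0,1)^h$ and take the key
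$$
D_w=\{y_w\}\times(z_w+H_w),\qquad U_w=\{y_w+Mw\}\times(z_w+s_w+H_w)
$$
in direction $i$, where $z_w\in\T^h$. For each $l>b$ take also a key $\{a\},\{a+e_l\}$ in direction $l$. With generic choices, all marked points are distinct and interior to their facets. Condition $(*)$ is clear.

Let $T\ni0$ be a tiling complement of $Q$ which satisfies \eqref{eq:tmatch}. The one-point keys make $T$ invariant under $\{0\}\times\Z^h$. The other keys make the projection of $T$ to $\R^b$ invariant under each $Mw$, so this projection contains $M\Z^b$. The points of $T$ above $Mp$ form a single coset $f(p)$ of $\Z^h$, since two cosets would give overlapping cubes. Comparing $T+D_w$ and $T+U_w$ above $y_w+M(p+w)$ gives \eqref{eq:T}.

Conversely, if $f$ solves \eqref{eq:T}, then $\{(Mp,z):p\in\Z^b,\ z\equiv f(p)\bmod\Z^h\}$ is a tiling complement of $Q$ which satisfies \eqref{eq:tmatch}.

We turn to spectra. For $\xi=(\eta,j)$, the equations \eqref{eq:smatch} of the one-point keys say that $j\in\Z^h$. Given this, both sums for the key $(D_w,U_w)$ vanish if $j\notin H_w^\perp$. If $j\in H_w^\perp$, they are equal exactly when
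$$
w\cdot M^\top\eta+j\cdot s_w=0\quad\text{in }\T .
$$
Let $\Lambda\ni0$ be a spectrum of $Q$ which satisfies \eqref{eq:smatch}. Then $\Lambda\subseteq\R^b\times\Z^h$. For each $k\in\Z^h$ it contains a point $(\eta_k,k)$, since otherwise $\ee(k\cdot z)$ would be orthogonal to the whole basis. The function $\alpha(k)=-M^\top\eta_k$ then solves \eqref{eq:S}.

Conversely, let $\alpha$ solve \eqref{eq:S}. The set $\{(\eta,k):k\in\Z^h,\ M^\top\eta\equiv-\alpha(k)\bmod\Z^b\}$ satisfies \eqref{eq:smatch}. It is a spectrum of $Q$, as one sees by expanding first in $z$ and then in $y$. Theorem \ref{th:keys} completes the proof.
\end{proof}

A homomorphism $f$ solves \eqref{eq:T} exactly when its transpose solves \eqref{eq:S}, in agreement with Fuglede's theorem on lattices. This correspondence breaks down for quadratic solutions.

\begin{theorem}\label{th:cube}
Let $d\ge6$. There are smooth compactly supported vector fields $X$ and $Y$ on $\R^d$ such that, for all sufficiently small $\eps>0$,
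\begin{itemize}
\item[(a)] $(\mathrm{id}+\eps X)(Q)$ is a tile but is not spectral;
\item[(b)] $(\mathrm{id}+\eps Y)(Q)$ is spectral but is not a tile.
\end{itemize}
Both domains are star-shaped about the centre of $Q$.
\end{theorem}
\begin{proof}
A keyed cube is the intersection of $d$ sets of the form \eqref{eq:slab}, which gives the last assertion. By Proposition \ref{prop:cube}, we need data for which only \eqref{eq:T} is solvable, and data for which only \eqref{eq:S} is. It suffices to treat $d=6$, since increasing $h$ by appending zero coordinates to $H_w$ and $s_w$ affects the solvability of neither system.

(a) Take $b=h=3$, and let $W$ consist of the vectors $e_i$ and $e_i+e_l$, $i\ne l$. With $E=\{0,\frac12\}^3\le\T^3$, put
$$
\begin{array}{lll}
H_w=\{z\in E:z_i=0\},& s_w=0,&\text{for } w=e_i,\\[2pt]
H_w=\{z\in E:z_1+z_2+z_3=0\},& s_w=(\frac12,0,0),&\text{for } w=e_i+e_l.
\end{array}
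$$
Consider the $E$-valued function
$$
f(p)=\frac12\left(\binom{p_2}{2}+p_2p_3,\ \binom{p_3}{2}+p_3p_1,\ \binom{p_1}{2}+p_1p_2\right).
$$
Its $i$-th coordinate does not depend on $p_i$. The sum of its coordinates is $\frac12\binom{\sigma}{2}$, where $\sigma=p_1+p_2+p_3$, and $\binom{\sigma+2}{2}-\binom{\sigma}{2}=2\sigma+1$ is odd. Hence $f$ solves \eqref{eq:T}.

Suppose that $\alpha$ solves \eqref{eq:S}. Let $u=(1,1,1)$ and $g_i(k)=\alpha_i(k+u)-\alpha_i(k)$. The equations for $w=e_i$ show that $\alpha_i$ has the periods $e_i$ and $2u$. The equations for $w=e_i+e_l$, $j=u$ read
$$
g_1+g_2=g_1+g_3=g_2+g_3=\tfrac12 .
$$
So the $g_i$ are all equal to one function $g$, with $2g=\frac12$. This function has the periods $e_1,e_2,e_3$, so it is constant. But then
$$
0=\alpha_1(2u)-\alpha_1(0)=2g=\tfrac12\quad\text{in }\T,
$$
a contradiction.

(b) Take $b=4$, $h=2$ and
$$
\alpha(k)=\left(\frac{(k_1+k_2)^2}{8},\ \frac{(k_1-k_2)^2}{8},\ -\frac{k_1^2+k_2^2}{4},\ \frac{k_1^2}{4}\right).
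$$
The data, together with the values of $w\cdot\alpha$, are as follows.
$$
\renewcommand{\arraystretch}{1.25}
\begin{array}{c|c|c|c}
w&\text{generator of }H_w&s_w&w\cdot\alpha(k)\\ \hline
w_0=(0,0,0,1)&(\frac12,0)&0&k_1^2/4\\
w_1=(1,0,0,0)&(\frac14,\frac14)&0&(k_1+k_2)^2/8\\
w_2=(0,1,0,0)&(\frac14,-\frac14)&0&(k_1-k_2)^2/8\\
w_3=(1,1,1,0)&(0,0)&0&0\\
w_4=(0,0,1,1)&(0,\frac12)&0&-k_2^2/4\\
w_5=(1,1,0,1)&(0,\frac12)&(\frac12,0)&k_1^2/2+k_2^2/4
\end{array}
$$
Modulo $1$, the sequence $n^2/8$ has period $4$, the sequence $n^2/4$ has period $2$, and $n^2/2=n/2$. The last column therefore shows that $\alpha$ solves \eqref{eq:S}.

Suppose that $f$ solves \eqref{eq:T}, and put $g(p)=f(p+w_0)-f(p)\in H_{w_0}$. For $1\le l\le4$ the second difference
$$
g(p+w_l)-g(p)=\bigl(f(p+w_0+w_l)-f(p+w_0)\bigr)-\bigl(f(p+w_l)-f(p)\bigr)
$$
lies in $H_{w_0}\cap H_{w_l}=\{0\}$. The vectors $w_1,\dots,w_4$ generate $\Z^4$, so $g$ is constant, and $f(2w_0)-f(0)=2g=0$.

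On the other hand, $2w_0=w_4+w_5-w_3$. The first coordinate of $f$ is unchanged by a step $w_3$ or $w_4$, and changes by $\frac12$ in a step $w_5$. So the first coordinate of $f(2w_0)-f(0)$ is $\frac12$, a contradiction.
\end{proof}

\section{Star-shaped sets and balls in low dimensions}\label{sec:low}

To lower the dimension we replace the cube by other domains $P$. The sections of $P$ will be built from lifts of a few fixed finite sets. A change of lift does not affect the Hadamard property, and we use this freedom to choose the shape of $P$.

Let $L\le\Z^n$ be a subgroup, $G=\Z^n/L$, and let $\cA$ be a finite family of $m$-element subsets of $G$. For a bounded measurable $K\subset\R^n$ put
$$
K(x)=\{k\in\Z^n:x+k\in K\}.
$$
We say that $K$ is {\em of type} $\cA$ if, for almost every $x$, the quotient map sends $K(x)$ bijectively onto a translate of a member of $\cA$. A member {\em occurs} in $K$ if it arises in this way for a set of $x$ of positive measure.

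\begin{proposition}\label{prop:layers}
Let $P\subset\R^n\times(0,1)$, $n\ge2$, be a bounded open set which satisfies $(*)$ in the last direction. Let $K^-,K^+\subset\R^n$ be interiors of finite unions of convex polytopes, such that $P$ coincides with $\R^n\times(0,1)$ near each point of $K^-\times\{0\}$ and of $K^+\times\{1\}$. Assume that
\begin{itemize}
\item[(i)] $K^-$, $K^+$ and almost all sections $\{x:(x,z)\in P\}$, $0<z<1$, are of type $\cA$, and each member of $\cA$ occurs in $K^-$ or $K^+$;
\item[(ii)] $K^+-K^-$ contains a translate of a finite set $\Gamma\ni0$ which generates $L$.
\end{itemize}
Then there are keys on $K^-\times\{0\}$ and $K^+\times\{1\}$ such that the keyed domain $\W$ is a tile (resp.\ spectral) if and only if the members of $\cA$ have a common tiling complement (resp.\ a common spectrum) in $G$.
\end{proposition}
\begin{proof}
The vectors $v$ with $v+\Gamma\subset K^+-K^-$ form a non-empty open set. Avoiding countably many hyperplanes, we choose such a $v$ for which the sets
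$$
N^-=\partial K^-+\Z^n,\qquad N^+=\partial K^+-v+\Z^n
$$
meet in a set of dimension at most $n-2$. Put $F^-(x)=K^-(x)$ and $F^+(x)=K^+(x+v)$. Then $F^\pm$ is locally constant off $N^\pm$, and
\begin{equation}\label{eq:shift}
F^\pm(x+k)=F^\pm(x)-k\qquad(k\in\Z^n).
\end{equation}
Call $x$ {\em regular} if $x\notin N^-\cup N^+$. We identify $\R^n$ with $\R^n\times\{0\}$, and put $\omega=(v,1)$. For regular $x$, each of the sets $F^\pm(x)$ has $m$ elements and has a translate inside $P$.

We use two kinds of keys. For each $\ell\in\Gamma$ we take a key $\{a\},\{a+\ell+\omega\}$, which is possible by the choice of $v$. Next, at regular points the pair $(F^-(x),F^+(x))$ takes finitely many values up to simultaneous translation. For each value we choose one corresponding $x$ and take the key
$$
D=x+F^-(x),\qquad U=x+\omega+F^+(x).
$$
Each choice ranges over an open set, so the marked points can be made distinct.

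For these keys, \eqref{eq:tmatch} says that $T$ is invariant under $\omega$ and $L$, and that
\begin{equation}\label{eq:tlayer}
T+F^-(x)=T+F^+(x)\quad\text{for all regular }x.
\end{equation}
Similarly, \eqref{eq:smatch} says that each $\xi\in\Lambda-\Lambda$ has integer inner product with $\omega$ and with all elements of $L$, and that
\begin{equation}\label{eq:slayer}
\sum_{k\in F^-(x)}\ee(\xi\cdot k)=\sum_{k\in F^+(x)}\ee(\xi\cdot k)\quad\text{for all regular }x.
\end{equation}
When \eqref{eq:tlayer} or \eqref{eq:slayer} holds, the common value of its two sides does not depend on $x$. Indeed, the left side is locally constant off $N^-$ and the right side off $N^+$. Together they define a locally constant function on the connected set $\R^n\setminus(N^-\cap N^+)$.

{\em Tilings.} Let $T\ni0$ be a tiling complement of $\W$. By Theorem \ref{th:keys} and \eqref{eq:shift}, the set $T+F^\pm(x)$ is invariant under $\Z^n$. It meets $\Z^n$, so it contains $\Z^n$. The sum has no repetitions, since $T$ is a tiling complement of $P$. Hence $T_0=T\cap\Z^n$ is a tiling complement in $\Z^n$ of every $F^\pm(x)$ with $x$ regular. It is invariant under $L$, so it descends to a common tiling complement of $\cA$.

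Conversely, let $T_0\subseteq\Z^n$ be the preimage of a common tiling complement. Every set of type $\cA$ tiles $\R^n$ with $T_0$, so $T=T_0+\Z\omega$ is a tiling complement of $P$. It is invariant under $\omega$ and $L$, and both sides of \eqref{eq:tlayer} equal $\Z^n+\Z\omega$. Thus $\W$ is a tile.

{\em Spectra.} Let $\Lambda\ni0$ be a spectrum of $\W$, and hence of $P$. Let $\Theta\subseteq\T^n$ be the projection of $\Lambda$ to the first $n$ coordinates, taken modulo $\Z^n$. Then $\Theta\subseteq L^\perp=\ft G$. By \eqref{eq:shift}, the common value in \eqref{eq:slayer} is unchanged on multiplication by $\ee(-\xi\cdot k)$ for any $k\in\Z^n$. So it is zero unless $\xi'\in\Z^n$. Thus the characters in $\Theta$ are orthogonal on every member of $\cA$.

Suppose that $|\Theta|<m$, and let $F=F^-(x)$ with $x$ regular. There are numbers $c_k$, $k\in F$, not all zero, with $\sum_kc_k\ee(-\lambda\cdot k)=0$ for all $\lambda\in\Lambda$. Take a small ball $V$ with $V+F\subseteq P$. The non-zero function $\sum_kc_k\chi_{V+k}$ is then orthogonal to the whole basis, which is impossible. So $\Theta$ is a common spectrum.

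Conversely, let $\Theta\subset\R^n$ be a set of representatives of a common spectrum, and let $K$ be of type $\cA$. For almost every $x$ the matrix $\bigl(\ee(-\theta\cdot(x+k))\bigr)_{\theta\in\Theta,\,k\in K(x)}$ is Hadamard. Hence
$$
f\mapsto\Bigl(m^{-1/2}\sum_{k\in K(x)}f(x+k)\,\ee(-\theta\cdot(x+k))\Bigr)_{\theta\in\Theta}
$$
is unitary from $L^2(K)$ onto $L^2(\T^n)^m$. Taking Fourier coefficients shows that $\Theta+\Z^n$ is a spectrum of $K$, and $|K|=m$. Expanding first on the sections of $P$ and then in $z$, we find that
$$
\Lambda=\{(\lambda,\ j-\lambda\cdot v):\ \lambda\in\Theta+\Z^n,\ j\in\Z\}
$$
is a spectrum of $P$. Its elements have integer inner products with $\omega$ and with $L$. For $\xi\in\Lambda-\Lambda$, both sides of \eqref{eq:slayer} equal $m$ if $\xi'\in\Z^n$, and both vanish otherwise. Thus $\W$ is spectral.
\end{proof}

The hypotheses are preserved when $P$ and $K^\pm$ are multiplied by $(-\frac12,\frac12)$ in a new coordinate, placed before the last one, while $L$ becomes $L\times\Z$ and $\Gamma$ becomes $\Gamma\times\{0,1\}$. So in the next two theorems it suffices to construct $P$ in the lowest dimension. In every example below, each section of $\ov P$ is a union of closed convex sets of diameter at least $1$, which gives $(*)$.

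We quote the following results of Zhang \cite[Sections 3 and 4]{zhang}.
\begin{itemize}
\item[(Z1)] In $\Z_{12}^2$, the sets $\langle(0,1)\rangle$, $\langle(1,1)\rangle$ and $\langle(4,2)\rangle+\{0,(1,2)\}$ have a common spectrum but no common tiling complement.
\item[(Z2)] In $\Z_{12}^2$, the sets $\langle(1,0)\rangle$, $\langle(1,-1)\rangle$ and $\langle(4,10)\rangle+\{0,(3,0)\}$ have a common tiling complement but no common spectrum.
\item[(Z3)] The group $\Z_{60}\times\Z_{12}$ contains a spectral set which is not a tile, and a tile which is not spectral. On each of these two explicit sets the second coordinate takes all $12$ values.
\end{itemize}

\begin{theorem}\label{th:star}
For every $d\ge4$, both directions of the Spectral Set Conjecture fail for bounded star-shaped open sets in $\R^d$.
\end{theorem}
\begin{proof}
Suppose that $K^-$ and $K^+$ are open and star-shaped about $0$, and put
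\begin{equation}\label{eq:two}
P=\bigl(K^-\times(0,\tfrac12)\bigr)\cup\bigl((K^-\cap K^+)\times\{\tfrac12\}\bigr)\cup\bigl(K^+\times(\tfrac12,1)\bigr).
\end{equation}
Extending the two cylinders to $z=-\infty$ and $z=+\infty$ gives an open set which is star-shaped about $(0,\frac12)$. The keyed domain of Proposition \ref{prop:layers} is the intersection of this set with a slab \eqref{eq:slab}. So it is star-shaped when $\eps$ is small.

Take $n=3$ and $L=\Z e_3$, so that $G=\Z^2$. Let $K^-$ be the interior of
$$
\bigl([-6,6]\times[-\tfrac12,\tfrac12]\times[-\tfrac12,0]\bigr)\cup\bigl([-\tfrac12,\tfrac12]\times[-6,6]\times[0,\tfrac12]\bigr),
$$
and let
$$
K^+=\{t_1b_1+t_2b_2+t_3e_2:\ |t_1|<3,\ |t_2|<1,\ |t_3|<\tfrac12\},
$$
where either
$$
b_1=(-2,4,1),\ b_2=(1,1,0)\qquad\text{or}\qquad b_1=(2,2,1),\ b_2=(3,0,1).
$$
In both cases $b_1,b_2,e_2$ is a basis of $\Z^3$. The sets $K^\pm$ are star-shaped neighbourhoods of $0$. Since $\pm\frac12e_3\in\ov{K^-}$, we have $\pm\frac12e_3\in K^+-K^-$, which gives (ii). Condition (i) holds for the family consisting of
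$$
\{0,\dots,11\}\times\{0\},\qquad\{0\}\times\{0,\dots,11\},\qquad\{k\bar b_1+l\bar b_2:\ 0\le k\le5,\ 0\le l\le1\},
$$
where $k,l$ are integers and the bar denotes projection to $\Z^2$.

A common tiling complement of the first two sets is invariant under $12\Z^2$. A common spectrum of them which contains $0$ consists of characters trivial on $12\Z^2$. So we may test the family in $\Z_{12}^2$. There it is exactly the family (Z1) in the first case and (Z2) in the second, written in the basis formed by the generators of the first two sets. Indeed, modulo $12$,
\begin{align*}
(4,2)&=-2(0,1)+4(1,1),& (1,2)&=(0,1)+(1,1),\\
(4,10)&=2(1,0)+2(1,-1),& (3,0)&=3(1,0).
\end{align*}
The theorem now follows from Proposition \ref{prop:layers}.
\end{proof}

\begin{theorem}\label{th:ball}
For every $d\ge3$, both directions of the Spectral Set Conjecture fail for interiors of compact subsets of $\R^d$ homeomorphic to the closed $d$-ball.
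\end{theorem}
\begin{proof}
Take $n=2$, $L=60\Z\times12\Z$ and $\cA=\{A\}$, where $A$ is either of the sets in (Z3). Let $R$ be a large integer. We lift $A$ bijectively to a set $F\subset\Z\times\{0,\dots,11\}$. In each row $r=0,\dots,11$ we single out one point, and give it a first coordinate $rR+O(1)$. The other points of the row get first coordinates $(r+2)R+O(1)$ if $r$ is even, and $(r-2)R+O(1)$ if $r$ is odd. The errors are bounded independently of $R$. We choose them so that points of the same row are at distance at least $2$.

Let $P$ be the interior of $(F\times\{0\})+C$, where $C$ is the twisted cube
$$
C=\{(x+2R(2z-1)y,\ y,\ z):\ 0\le x,y,z\le1\}.
$$
Every section of $C$ is a fundamental parallelogram of $\Z^2$. So (i) holds, with $K^\pm$ the interior of $F+\{(x\pm2Ry,y):0\le x,y\le1\}$.

The set $K^+-K^-$ contains $a-\tilde a+(t,\pm\frac12)$ for all $a,\tilde a\in F$ and $R<t<3R$. Put $v=(2R,-\frac12)$. Taking $a=\tilde a$, we see that $K^+-K^-$ contains $v$ and $v+(60,0)$. Taking $a$ in row $11$ and $\tilde a$ in row $0$, we see that it contains $v+(60j,12)$ for some integer $j$. This gives (ii). The keyed domain is the image of $P$ under a diffeomorphism of $\R^3$, so it remains to show that $\ov P$ is a closed ball.

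Two copies of $C$ can meet only if they belong to consecutive rows. The copies at $a$ and $a+(k,1)$ meet in a parallelogram on their boundaries if $|k|<2R-1$, and they are disjoint if $|k|>2R+1$. For our lifts $|k|$ is $R+O(1)$, $3R+O(1)$ or $5R+O(1)$. The first case arises exactly for the following pairs:
\begin{itemize}
\item the distinguished points of two consecutive rows;
\item any other point of an even row $r$, and the distinguished point of row $r+1$;
\item any other point of an odd row $r$, and the distinguished point of row $r-1$.
\end{itemize}
So the contact graph is a tree. We can therefore build $\ov P$ by adding one closed ball at a time, each meeting the previous union in a single closed disc on the boundary of both. Gluing two $3$-balls along such a disc gives a $3$-ball, by the Schoenflies theorem on the $2$-sphere.
\end{proof}

For the direction ``tile $\Rightarrow$ spectral'' one cannot obtain such examples in the plane. A topological disc with piecewise smooth boundary which tiles by translation also tiles with a lattice \cite{gbn,kenyon}, and is therefore spectral. We do not know whether Theorem \ref{th:star} holds for $d=3$, or Theorem \ref{th:cube} for $d=3,4,5$.

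\section{Periodicity questions}\label{sec:periodic}

A tiling is {\em periodic} if it is invariant under a lattice of full rank. Convex tiles always have periodic tilings. Greenfeld and Tao \cite{gt} proved that for some $k$ there is a finite tile $F\subset\Z^k$ which has none, and connected examples in Euclidean space were derived from it in \cite{gk}. Much earlier, Stein \cite{stein} had found a star-shaped tile with no lattice tiling. Combining Proposition \ref{prop:layers} with a similar cluster of cubes gives the following.

\begin{theorem}\label{th:aperiodic}
For all sufficiently large $d$ there is a bounded star-shaped open set in $\R^d$ which tiles by translation but has no periodic tiling.
\end{theorem}
\begin{proof}
Let $F=\{0,f_1,\dots,f_s\}\subset\Z^k$ be the tile of \cite{gt}. Appending a zero coordinate if necessary, we may assume that $k$ is even. Put $n=s+k$, and let $L$ be the kernel of the map $\Z^s\times\Z^k\to\Z^k$ given by $(a,x)\mapsto x+\sum_i a_if_i$. It is generated by the vectors $(e_i,-f_i)$.

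Let $\Sigma\subset\R^s$ be the interior of $\{0,e_1,\dots,e_s\}+[-\frac12,\frac12]^s$. For a large integer $R$, let $\Pi^+$ be the product of $k/2$ copies of the open parallelogram with centre $0$ and sides $(1,0)$, $(R,1)$. Define $\Pi^-$ in the same way with the sides $(0,1)$, $(1,R)$. Both are fundamental domains of $\Z^k$, and $\Pi^+-\Pi^-$ contains $-F$ when $R$ is large.

The sets $K^\pm=\Sigma\times\Pi^\pm$ are star-shaped about $0$ and of type $\{F\}$. Their difference contains $0$ and all the $(e_i,-f_i)$. With $P$ as in \eqref{eq:two}, Proposition \ref{prop:layers} gives a star-shaped tile $\W\subset\R^{n+1}$. Higher dimensions are reached as before.

Suppose that $\W$ has a tiling complement $T\ni0$ which is invariant under a full lattice $\Delta$. In the proof of Proposition \ref{prop:layers} we saw that, for regular $x$, the discrete set $T+F^-(x)$ is invariant under $\Z^n$. It is also invariant under $\Delta$. So the group $\Delta+\Z^n$ is discrete, and $\Delta\cap\Z^n$ has finite index in $\Z^n$. This subgroup preserves $T_0=T\cap\Z^n$. Hence $T_0$ descends to a periodic tiling complement of $F$, a contradiction.
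\end{proof}

\end{document}
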